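\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}{Condition}
\newtheorem{thma}{Theorem}
\newtheorem{coralph}[thma]{Corollary}
\renewcommand{\thethma}{\Alph{thma}}
\newcommand{\eps}{\varepsilon}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\LLL}{\mathcal{L}}
\newcommand{\UUU}{\mathcal{U}}
\newcommand{\CCC}{\mathcal{C}}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bb}{\bar b}
\DeclareMathOperator{\li}{li}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Margulis asymptotics without pinching]{The optimal error term in Margulis asymptotics without curvature pinching}
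\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the error term in Margulis's formula for closed geodesics on non-compact negatively curved manifolds whose curvature may approach both $0$ and $-\infty$. Under strong positive recurrence, the relative error is smaller than every power of $1/T$. This holds for all surfaces, and in every dimension when the limit set is full, in particular in finite volume. No better rate holds in general. Moreover, if the curvature is allowed to tend to $-\infty$, however slowly, then a generic metric has no power saving, and its Bowen--Margulis measure does not mix exponentially.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Overview}

Margulis proved that a closed negatively curved manifold with entropy $\delta$ has asymptotically $e^{\delta T}/\delta T$ closed geodesics of length at most $T$ \cite{Mar}. Climenhaga, Thompson and Wang \cite{CTW} recently built a thermodynamic formalism for non-compact manifolds whose curvature is negative but not pinched. Assuming strong positive recurrence (SPR) and mixing, they obtain a unique measure of maximal entropy. They also count closed orbits through a compact set up to a factor of order $T$, and they name the Margulis asymptotics as a motivating goal.

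In this paper we prove those asymptotics with an error term, and show that the error term cannot be improved. Theorems \ref{thm:main} and \ref{thm:sharp} can be summarized as follows.
\begin{quote}
\emph{On a negatively curved SPR manifold that is a surface or has finite volume, Margulis's formula holds with relative error $O(T^{-N})$ for every $N$. No curvature bounds are needed. Every faster rate fails on some such surface.}
\end{quote}
For countable Markov shifts, SPR is equivalent to a spectral gap \cite{CS}, so one might expect exponential rates. Theorem \ref{thm:generic} shows that this fails as soon as pinching is dropped.
\begin{quote}
\emph{Start from a cusped hyperbolic manifold, and allow the curvature to tend to $-\infty$ at any prescribed speed. A generic nearby conformal metric is SPR, but has neither a power saving nor exponential mixing.}
\end{quote}

\subsubsection*{Relationship to previous work}
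The literature is discussed in \S\ref{sec:previous}. The proofs have three new ingredients.

\smallskip
\textsc{A renewal coding}.
We code closed geodesics by a free semigroup, using the geometry near a single point. Nothing is assumed about the ends beyond SPR.

\smallskip
\textsc{Cancellation from a compact subsystem}.
Derivatives of the flow are uncontrolled along long excursions. We find all the cancellation we need inside a compact set of almost full entropy. At frequency $b$ this costs only a factor $b^{-\kappa}$, with $\kappa$ as small as we like.

\smallskip
\textsc{Clusters of lengths}.
A passage through very negative curvature makes a geodesic forget its past. Lengths then become almost exactly additive, and a small perturbation forces many of them to coincide.

\subsubsection*{Discussion of conditions}
Conditions \ref{cond:basic} and \ref{cond:SPR} below are the standing assumptions. We use the geometric form of SPR \cite{ST1,Yang,CDST}; see \cite[\S1.1]{CTW} for its relation to the dynamical form. Condition \ref{cond:thick} is used only in \S\ref{sec:four}. We do not assume mixing.

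Our results concern Riemannian manifolds and the zero potential. Theorem \ref{thm:main} does not cover proper limit sets in dimension at least three. The examples in Theorem \ref{thm:sharp} have infinite area.

\subsection{The prime geodesic theorem}

Let $M=X/\Gamma$ be a complete smooth Riemannian manifold of dimension $d\geq2$, with universal cover $X$. Fix $o\in X$ and put $|\gamma|=d(o,\gamma o)$. Let $\Lambda\subset\partial X$ be the limit set.

\begin{condition}\label{cond:basic}
The sectional curvature $K$ is negative, $M$ has a closed geodesic, $\Lambda$ has more than two points, and $\Gamma$ fixes no point of $\partial X$.
\end{condition}

For $E\subset\Gamma$, let $\delta(E)$ be the exponent of convergence of $\sum_{\gamma\in E}e^{-s|\gamma|}$, and put $\delta=\delta(\Gamma)$. Let $\Gamma_R$ be the set of $\gamma$ for which some geodesic from $\overline B(o,R)$ to $\overline B(\gamma o,R)$ has interior disjoint from $\Gamma B(o,R)$.

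\begin{condition}[SPR]\label{cond:SPR}
We have $\delta<\infty$, and $\delta(\Gamma_R)<\delta$ for some $R>0$.
\end{condition}

\begin{condition}\label{cond:thick}
Either $d=2$ or $\Lambda=\partial X$. The latter holds if $M$ has finite volume.
\end{condition}

Throughout, $W\subset M$ is a relatively compact open set that meets a closed geodesic. We write $\pi_W(T)$ for the number of oriented primitive closed geodesics of length at most $T$ that meet $W$, and $\li(x)=\int_2^x dt/\log t$.

\begin{thma}[Margulis asymptotics]\label{thm:main}
If $M$ satisfies Conditions \ref{cond:basic}--\ref{cond:thick}, then for every $W$ and every $N$,
\[
\pi_W(T)=\li(e^{\delta T})\bigl(1+O(T^{-N})\bigr).
\]
\end{thma}

\subsection{Optimality}

\begin{thma}[No better rate]\label{thm:sharp}
Let $\omega\colon(0,\infty)\to(0,\infty)$ satisfy $T^N\omega(T)\to0$ for every $N$. There are a smooth surface with $K\leq-1$ satisfying Conditions \ref{cond:basic}--\ref{cond:thick}, and a set $W$, such that
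\[
\limsup_{T\to\infty}\frac{|\pi_W(T)-\li(e^{\delta T})|}{\omega(T)e^{\delta T}}=\infty .
\]
\end{thma}

\subsection{Generic absence of a spectral gap}

Let $H\colon M\to[1,\infty)$ be a continuous proper function, which may grow as slowly as we please. Given $\eps_0>0$, put
\[
\UUU=\{u\in C^\infty(M): |u|+|\nabla u|\leq\eps_0/H,\ \ -\eps_0g\leq\Hess u\leq Hg\}.
\]
This is a closed subset of the Fr\'echet space $C^\infty(M)$, hence a Baire space. Write $g_u=e^{2u}g$.

\begin{thma}[Generic failure of exponential rates]\label{thm:generic}
Suppose that $(M,g)$ satisfies Conditions \ref{cond:basic} and \ref{cond:SPR}, has $K\leq-1$, and is not convex cocompact. If $\eps_0$ is small, then every $g_u$ with $u\in\UUU$ is SPR, with curvature $K_u\leq-\frac12$ and $|K_u|\leq2|K|+6H$. For a residual set of $u\in\UUU$, the metric $g_u$ has the following properties.
\begin{enumerate}
\item There are no $W$ and $c>0$ with $\pi_W(T)=\li(e^{\delta T})+O(e^{(\delta-c)T})$.
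\item The Bowen--Margulis probability measure $m$ does not mix exponentially under the geodesic flow $(\phi_t)$. More precisely, there is a compact set in $T^1M$ such that no bound
\[
\Bigl|\int f\cdot(f\circ\phi_t)\,dm-\Bigl(\int f\,dm\Bigr)^2\Bigr|\leq Ce^{-ct}\|f\|_{C^k}^2,\qquad c>0,
\]
holds for all $t\geq0$ and all smooth $f$ supported in that set.
\end{enumerate}
\end{thma}

The measure in (2) is finite by \cite{CDST}. Cusped hyperbolic manifolds are SPR, so Theorems \ref{thm:main} and \ref{thm:generic} combine as follows.

\begin{coralph}
Let $M$ be a non-compact hyperbolic manifold of finite volume, and let $\eps_0$ be small. For generic $u\in\UUU$, the relative error in Margulis's formula for $g_u$ is $O(T^{-N})$ for every $N$, but is not $O(e^{-cT})$ for any $c>0$.
\end{coralph}

\subsection{Previous results in the literature}\label{sec:previous}

\subsubsection*{Leading term}
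Roblin \cite{Rob} extended Margulis's formula to geometrically finite quotients of CAT$(-1)$ spaces with finite mixing Bowen--Margulis measure. Schapira and Tapie \cite{ST2} obtained the leading term of $\pi_W$ in pinched curvature without geometric finiteness. For orbit counting in rank one see Link \cite{Link}, and for measures of maximal entropy without pinching see \cite{CTW,LL}.

\subsubsection*{Error terms}
Power savings are known for closed surfaces \cite{Dol1,PS1}, for sufficiently pinched closed manifolds \cite{GLP}, and for geometrically finite hyperbolic manifolds \cite{Nau,LP}. Polynomial error terms are known for compact systems under Diophantine hypotheses \cite{Dol2,PS2,Can}. We know of no earlier error term in variable curvature when the non-wandering set is not compact.

\subsubsection*{Methods}
Our coding adapts the ``nice sets'' of complex dynamics \cite{Riv}, and relies on a growth-tightness theorem of Yang \cite{Yang}. The use of four-term sums and the passage to a counting theorem follow Dolgopyat \cite{Dol2} and Pollicott--Sharp \cite{PS2}. The selection of words in \S\ref{sec:four} is a Pliss-type argument, as in \cite{KM}. Locally constant roof functions are a classical obstruction to exponential mixing \cite{Pol}, and the renewal structure at a cone point is used in \cite{CP}. Lengths of individual geodesics are adjusted by small perturbations in \cite{DJ,Sch}.

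\subsection{Organization}

In \S\ref{sec:defns} we collect the geometric facts we need, and in \S\ref{sec:coding} we construct the coding. The main estimate is in \S\ref{sec:four}. Theorems \ref{thm:main}, \ref{thm:sharp} and \ref{thm:generic} are proved in \S\ref{sec:count}, \S\ref{sec:sharp} and \S\ref{sec:generic}, respectively.

\section{Definitions and basic properties}\label{sec:defns}

In \S\S\ref{sec:defns}--\ref{sec:count} we assume Conditions \ref{cond:basic} and \ref{cond:SPR}. Constants $c,C>0$ may change from line to line. We write $\overline X=X\cup\partial X$. An axial isometry $\gamma$ has translation length $\ell(\gamma)$ and fixed points $\gamma^\pm$.

\subsection{Lines and barriers}

Since $X$ has no flat strips, a line is determined by its endpoints. We use three known facts.

\begin{enumerate}
\item[(F1)] If $x_n$ and $y_n$ converge in $\overline X$ to the two endpoints of a line, then for large $n$ they are joined by a geodesic, and these geodesics converge to the line \cite[Lemma III.3.1]{Bal}.
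\item[(F2)] The set $\Lambda$ is perfect, and endpoint pairs of axes are dense in $\Lambda\times\Lambda$. Axial isometries are contracting and act with north--south dynamics. An endpoint of an axis is joined by a line to every other boundary point \cite{Ham,BF}.
\item[(F3)] There is $R_*>0$ with the following property \cite[Theorem C]{Yang}. Given $h\in\Gamma$, call $\gamma$ \emph{$h$-free} if there is no $t\in\Gamma$ such that $[o,\gamma o]$ passes within $R_*$ of both $to$ and $tho$. Then the set of $h$-free elements has exponent less than $\delta$.
\end{enumerate}
Fact (F3) is where SPR enters. By \cite{Yang}, SPR does not depend on the base point.

\subsection{A transversal}

By (F1) and (F2), uncountably many lines with endpoints in $\Lambda$ pass over $W$. Choose one, $c_*$, that is not an axis. Let $p^\pm$ be its endpoints, and take $o=c_*(0)$ over $W$. No nontrivial element of $\Gamma$ fixes both $p^-$ and $p^+$.

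Let $\Sigma$ be the exponential image of the closed ball of radius $r_0<\frac1{10}$ in $\dot c_*(0)^\perp$, with its normal coordinates. Put
\[
N^\pm=\{x\in\overline X:\angle_o(x,p^\pm)\leq r_1,\ d(o,x)\geq1/r_1\}.
\]
Distance to a point of $\partial X$ will mean the Busemann function vanishing at $o$. We choose $r_0$, and then $r_1$, so small that $\Sigma$ lies over $W$ and the following hold.
\begin{enumerate}
\item[(S1)] Any $x\in N^-$ and $y\in N^+$ are joined by a geodesic. It crosses $\Sigma$ at one interior point $z(x,y)$, which depends continuously on $(x,y)$. Geodesics from $\Sigma$ to $N^\pm$ are almost perpendicular to $\Sigma$.
\item[(S2)] The functions $z\mapsto d(x,z)+d(z,y)$ are uniformly strictly convex on $\Sigma$.
\end{enumerate}
The first follows from (F1). The second follows from Riccati comparison, because $K$ is bounded away from $0$ near $o$.

Put $\rho(y,y')=\max_{z\in\Sigma}\angle_z(y,y')$. This is a metric on $\partial X$ inducing the usual topology. The point $z(x,y)$ minimizes the function in (S2), so
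\begin{equation}\label{eqn:zLip}
|z(x,y)-z(x',y')|\leq C\bigl(\rho(x,x')+\rho(y,y')\bigr).
\end{equation}

\subsection{Jacobi tensors}

For a geodesic segment $c\colon[t,t']\to X$, let $B(c)$ be the value at $t'$ of the normal Jacobi tensor with value $0$ and derivative $I$ at $t$. Let $J$ be a Jacobi tensor that vanishes at some time before $t$ and is invertible afterwards. Constancy of Wronskians gives
\[
J(t)J(t')^{-1}=(U-V)^{-1}B(c)^{-1}.
\]
Here $U=J'(t)J(t)^{-1}\geq0$, and $V\leq0$ is the same quantity for the tensor vanishing at $t'$. If $c$ starts on $\Gamma\Sigma$ and has length at least $1$, then $-V\geq a_0I$ for a fixed $a_0\in(0,1]$. For such $c$, put $\mm(c)=a_0^{-1}\|B(c)^{-1}\|$. Then
\begin{equation}\label{eqn:Jacobi}
\|J(t)J(t')^{-1}\|\leq\mm(c).
\end{equation}
In particular, $\mm$ is submultiplicative when a segment is cut at points of $\Gamma\Sigma$ into such pieces.

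\subsection{Adjusting lengths}

\begin{lemma}\label{lem:tune}
Let $c_i$ be geodesic arcs of a fixed length in a fixed compact set, with disjoint embedded $\varrho$-tubes. Let $0\leq\eta_i\leq\eta\leq\varrho^2$. There is a smooth $u\geq0$, supported in the tubes, with $\|u\|_{C^2}\leq C\eta\varrho^{-2}$, such that each $c_i$ is a geodesic of $e^{2u}g$ up to parametrization and is longer by exactly $\eta_i$.
\end{lemma}

\begin{proof}
In Fermi coordinates $(t,y)$ along $c_i$, take $u=\theta_i\psi_1(t)\psi_2(|y|/\varrho)$. Here $\psi_1,\psi_2$ are fixed bump functions, and $\psi_2=1$ near $0$. The gradient of $u$ is tangent to $c_i$, so $c_i$ remains a geodesic. A suitable $\theta_i\in[0,C\eta]$ gives the required length.
\end{proof}

\section{A renewal coding}\label{sec:coding}

\subsection{Nice sets}

Let $B^\pm(t)\subset\partial X$ be the open $\rho$-balls of radius $t$ about $p^\pm$. A line from $\xi$ to $\zeta$ is \emph{$t$-marked at $\gamma$} if $\xi\in\gamma B^-(t)$ and $\zeta\in\gamma B^+(t)$. For small $t$ it then crosses $\gamma\Sigma$, and we order marks by these crossings. Let $G(t)$ be the set of $\gamma\neq1$ such that some line is $t$-marked at $1$ and later at $\gamma$.

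\begin{lemma}\label{lem:contract}
For small $r$, every $\gamma\in G(4r)$ satisfies $|\gamma|\geq10$ and $\gamma(N^+\cup\Sigma)\subset N^+$, and $\gamma$ contracts $\rho$ on $N^+$ by a factor of at least $16$. The same holds for $\gamma^{-1}$ and $N^-$.
\end{lemma}

\begin{proof}
As $r\to0$, the minimum $R$ of $|\gamma|$ over $G(4r)$ tends to infinity. Otherwise some $\gamma\neq1$ would fix $p^-$ and $p^+$. For $\gamma\in G(4r)$, the set $\gamma\Sigma$ is seen from $o$ within angle $4r+O(1/R)$ of $p^+$. Hence $\gamma\Sigma\subset N^+$, and symmetrically $\Sigma\subset\gamma N^-$.

Let $x\in\Sigma$ and $y,y'\in N^+$. The geodesics from $x$ to $\gamma y$ and $\gamma y'$ cross $\gamma\Sigma$, so $\gamma y\in N^+$. By \eqref{eqn:zLip}, the crossing points are at most $C\rho(y,y')$ apart. Euclidean comparison gives $\angle_x(\gamma y,\gamma y')\leq C\rho(y,y')/R$.
\end{proof}

Fix such an $r$. The sets $P_\gamma=\gamma B^+(2r)$ with $\gamma\in G(2r)$ will be called \emph{pieces}. By Lemma \ref{lem:contract}, $P_\gamma\subset B^+(3r)$ and $p^-\in\gamma B^-(3r)$.

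\begin{lemma}\label{lem:nice}
There is an open set $D^+$ with $B^+(r)\subset D^+\subset B^+(3r/2)$ such that every piece is contained in $D^+$ or disjoint from it.
\end{lemma}

\begin{proof}
Take a finite family of pieces that is connected through intersections, and let $\gamma$ be a member with $|\gamma|$ least. We claim that the union of the family lies in $\gamma B^+(3r)$.

Remove $P_\gamma$. By induction, each remaining connected subfamily lies in $\gamma'B^+(3r)$ for one of its members $\gamma'$. This set contains a point $\zeta\in P_\gamma$. The line from $p^-$ to $\zeta$ is $3r$-marked at $1$, $\gamma$ and $\gamma'$. These marks come in that order, since $|\gamma|\leq|\gamma'|$ and distinct marks are far apart. Thus $\gamma^{-1}\gamma'\in G(4r)$. So $\gamma^{-1}\gamma'B^+(3r)$ has diameter less than $r$. As it meets $B^+(2r)$, it lies in $B^+(3r)$. This proves the claim.

Every connected family therefore has diameter at most $6r/16<r/2$. Let $D^+$ be the union of $B^+(r)$ and all pieces joined to it by a finite chain of pieces.
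\end{proof}

Define $D^-$ in the same way from the sets $\gamma^{-1}B^-(2r)$. From now on, a line is \emph{marked at $\gamma$} if it goes from $\gamma D^-$ to $\gamma D^+$. Put
\[
S=\{\gamma\in G(2r):\gamma D^+\subset D^+,\ \gamma^{-1}D^-\subset D^-\},
\]
and let $\AAA$ be the set of elements of $S$ that are not products of two elements of $S$.

\begin{proposition}\label{prop:free}
The set $S$ is a free semigroup on $\AAA$. Primitive cyclic words in $\AAA$ correspond bijectively to oriented primitive closed geodesics that have a marked lift. The word $w$ gives a geodesic of length $\ell(w)$.
\end{proposition}

\begin{proof}
If a line is marked at $\gamma_1$ and later at $\gamma_2$, then $\gamma_1^{-1}\gamma_2\in S$ by Lemma \ref{lem:nice}. Conversely, for $w\in S$, every line from $D^-$ to $wD^+$ is marked at $1$ and later at $w$. It follows that $S$ is a semigroup. It also follows that the marks of such a line between $1$ and $w$ are exactly the $u\in S$ with $u^{-1}w\in S$. These marks are linearly ordered, so $w$ factors uniquely into letters.

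For $w\in S$, we have $w\overline{D^+}\subset P_w\subset D^+$. So $w$ has a fixed point in $D^+$, and likewise one in $D^-$. The line joining them is the axis of $w$, and its marks spell $w$ periodically. Conversely, the marks of a marked axis are invariant under translation along it, and so spell a periodic word.
\end{proof}

A word $w$ with $n$ letters has $|w|\geq n$, and $\bigl||ww'|-|w|-|w'|\bigr|\leq1$.

\subsection{The growth gap}

Let $\pi_*(T)$ count the closed geodesics of Proposition \ref{prop:free} with length at most $T$. They all meet $W$.

\begin{proposition}\label{prop:gap}
We have $\delta(\AAA)<\delta(S)=\delta$. For every relatively compact open $W'\supset W$, there is $c>0$ with $\pi_{W'}(T)=\pi_*(T)+O(e^{(\delta-c)T})$.
\end{proposition}

\begin{proof}
By (F2), there are axial elements $g_1,g_2$ with $g_1^\pm\in B^\pm(r)$, $g_2^\pm\in B^\mp(r)$ and $g_1^-\neq g_2^+$. The line from $g_1^-$ to $g_2^+$ is $r$-marked at $g_1^{-n}$ for large $n$, and its reverse is $r$-marked at $g_2^n$. Both properties are open.

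Given $C_1>0$, take $h=g_1^kg_2^k$ with $k$ large. By (F1), every line passing within $R_*+C_1$ of $to$ and $tho$, in either order, has a mark between these two points and far from both. So if $[o,\gamma o]$ lies within $C_1$ of a stretch of a line with no interior marks, then $\gamma$ is $h$-free.

This applies to each letter $a\in\AAA$. For a suitable $C_1$, it applies to a representative of each unmarked closed geodesic meeting $W'$. Thus (F3) gives $\delta(\AAA)<\delta$ and the last assertion.

Finally, cut $[o,\gamma o]$ at the first and last marks of the line containing it. This writes any $\gamma\in\Gamma$ as $uwu'$, with $u,u'$ both $h$-free and $w\in S\cup\{1\}$. The lengths add up to within a constant. Hence $\delta(S)=\delta$.
\end{proof}

\subsection{Transfer operators}

Let $Y=\overline{D^+}$. For $w\in S$ and $\xi\in Y$, put
\[
\tau_w(\xi)=d(w^{-1}o,\xi)=\min_{z\in\Sigma}\bigl(d(w^{-1}o,z)+d(z,\xi)\bigr).
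\]
Then $\bigl|\tau_w-|w|\bigr|\leq1$ and $\Lip(\tau_w)\leq1$. Also $\tau_{ww'}(\xi)=\tau_w(w'\xi)+\tau_{w'}(\xi)$ and $\tau_w(w^+)=\ell(w)$. For $s=\sigma+ib$ with $\sigma>\delta(\AAA)$, define
\[
\LLL_sf(\xi)=\sum_{a\in\AAA}e^{-s\tau_a(\xi)}f(a\xi).
\]
This is an analytic family of operators on Lipschitz functions on $Y$. The weights are summable and uniformly Lipschitz, and the maps are uniform contractions. So the Ruelle--Perron--Frobenius theorem applies \cite[Chapter 2]{MU}. The operator $\LLL_\sigma$ has a simple leading eigenvalue $\lambda(\sigma)$, a positive eigenfunction $\varphi_\sigma$, and the rest of its spectrum in a smaller disc. Moreover $\lambda'<0$ and
\[
\sum_{w\in\AAA^n}e^{-\sigma|w|}\asymp\lambda(\sigma)^n .
\]
Proposition \ref{prop:gap} gives $\lambda(\delta)=1$. The weights
\[
p_w(\xi)=e^{-\delta\tau_w(\xi)}\varphi_\delta(w\xi)/\varphi_\delta(\xi)\asymp e^{-\delta|w|}
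\]
sum to $1$ over $\AAA^n$.

For finite $\AAA_0\subset\AAA$, let $\nu$ be the Gibbs measure of the potential $-\delta\tau$ on $\AAA_0^\ZZ$, and let $P_0\leq0$ be its pressure \cite{Bow}. The measure $\nu$ is mixing, and
\begin{equation}\label{eqn:nu}
\sum_{v\in V}e^{-\delta|v|}\geq c\,e^{nP_0}\nu(V)\qquad\text{for }V\subset\AAA_0^n .
\end{equation}
As $\AAA_0$ increases to $\AAA$, the sum $\sum_{a\in\AAA_0}p_a$ tends uniformly to $1$. Hence $P_0\to0$.

\section{Four-term sums at a prescribed scale}\label{sec:four}

In this section we assume Condition \ref{cond:thick} and prove the following.

\begin{proposition}\label{prop:switch}
Fix $\kappa\in(0,1)$. There is a finite set $\Omega\subset S$ of words of equal length with the following property. For every large $b$, there are $\alpha_0,\alpha_1,\beta_0,\beta_1\in\Omega$, an integer $n\leq C\log b$, and a set $V\subset\AAA^n$ such that $\sum_{v\in V}e^{-\delta|v|}\geq b^{-\kappa}$, and
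\[
b^{-1-\kappa}\leq\Delta:=\sum_{i,j\in\{0,1\}}(-1)^{i+j}\tau_{u\alpha_iv\beta_j}(\xi)\leq b^{-1}
\]
for all $u\in S$, $v\in V$ and $\xi\in Y$.
\end{proposition}

The words $v$ will stay in a compact set. The past $u$ and the future $\xi$ are arbitrary.

\subsection{Tempered words}

A nonzero Jacobi field that vanishes at some time has convex increasing norm afterwards. This norm grows by a definite factor at each mark, because $K$ is bounded away from $0$ near $o$. So there is $\chi_0>0$ such that $\mm\leq Ce^{-\chi_0n}$ for every segment that runs between marks and spells $n$ letters. Fix a finite alphabet $\AAA_0$ with $|P_0|\leq\kappa\chi_0/4$. All geodesics from $\Sigma$ to $v\Sigma$, with $v$ a word in $\AAA_0$, lie over one compact set $Q$.

Each $x\in\AAA_0^\ZZ$ codes a line $c_x$. Let $f(i,j)$ be $\log\mm$ of the part of $c_x$ between its $i$th and $j$th marks. This is a subadditive cocycle, and it changes by a bounded amount when $i$ or $j$ changes by $1$. By Kingman's theorem, $f(0,n)/n\to-\chi$ almost surely and in $L^1(\nu)$, with $\chi\geq\chi_0$.

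Let $\eps_1>0$ be the constant, depending only on $\AAA_0$, that appears in \eqref{eqn:pert} below. Let $\eps>0$ be much smaller than $\kappa\eps_1$. Fix $k$ with $\int f(0,k)\,d\nu\leq(\eps-\chi)k$. Put $F(i,j)=f(ik,jk)$, with $F(i,i)=0$, and
\[
\Def(i,j)=\sum_{l=i}^{j-1}F(l,l+1)-F(i,j)\geq0 .
\]
Choose $L$ with $\chi kL=(1+\kappa/2)\log b+O(1)$. For large $b$, a set of $x$ of measure at least $\frac12$ satisfies
\[
\Def(0,L)\leq2\eps kL,\qquad|F(0,L)+\chi kL|\leq\eps kL .
\]
For such $x$, choose $0\leq i\leq j\leq L$ to minimize $\Def(i,j)-\eps_1k(j-i)$. Comparison with $(0,L)$ gives $j-i\geq(1-2\eps/\eps_1)L$. For $\eps$ small enough, it follows that
\begin{equation}\label{eqn:scale}
b^{-1-3\kappa/4}\leq e^{F(i,j)}\leq b^{-1-\kappa/4}.
\end{equation}
Minimality also gives, for $i\leq i'\leq j'\leq j$,
\begin{equation}\label{eqn:Pliss}
\Def(i',j')\geq\Def(i,j)-\eps_1k\bigl((i'-i)+(j-j')\bigr).
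\end{equation}
Let $v$ be the word of length $n=k(j-i)\leq2\chi_0^{-1}\log b$ between marks $ik$ and $jk$. Translate $c_x$ so that these marks are $1$ and $v$. Let $z_*,vz_*'$ be its crossings of $\Sigma$ and $v\Sigma$.

\subsection{Distortion}

For $z,z'\in\Sigma$, put $E(z,z')=d(z,vz')$, and let $\HHH=\partial_z\partial_{z'}E$ be the mixed Hessian. The first variation formula gives
\[
\HHH(e,e')=-\langle e^\perp,B(c)^{-1}(ve')^\perp\rangle,\qquad c=[z,vz'],
\]
where $\perp$ denotes the component normal to $c$. By (S1), $\mu:=\|\HHH(z_*,z_*')\|\asymp e^{F(i,j)}$.

\begin{lemma}\label{lem:distortion}
If $\theta$ is small and $|z-z_*|,|z'-z_*'|\leq\theta$, then $\|\HHH(z,z')-\HHH(z_*,z_*')\|\leq C\theta\mu$. The constant $C$ does not depend on $b$ or $x$.
\end{lemma}

\begin{proof}
Let $t_l$ be the time of mark $lk$ on $c_x$, and let $J$ have $J(t_i)=0$ and $J'(t_i)=I$. Put $\Theta_i=J(t_{i+1})^{-1}$, and $\Theta_l=J(t_l)J(t_{l+1})^{-1}$ for $i<l<j$. Then $B^{-1}=\Theta_i\cdots\Theta_{j-1}$. By \eqref{eqn:Jacobi},
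\[
\|\Theta_{i'}\cdots\Theta_{j'-1}\|\leq e^{F(i',j')}.
\]
Define $\tilde\Theta_l$ similarly along $[z,vz']$. We match the parametrizations and the parallel frames of the two geodesics at the middle, and use the same interior times $t_l$.

Over $Q$, the curvature is smooth and pinched. So the distance between the two geodesics is $O(\theta)$ and decays exponentially away from the ends. The same holds for the difference of their curvature operators. The Riccati equation contracts at a uniform rate over $Q$, so it holds for the difference of the tensors $J'J^{-1}$ as well, after unit time. Hence, for some $\eps_1>0$ depending only on $\AAA_0$,
\begin{equation}\label{eqn:pert}
\|\tilde\Theta_l-\Theta_l\|\leq C\theta e^{-2\eps_1kd_l},\qquad d_l=\min(l-i,\,j-1-l).
\end{equation}

Expand $\prod\tilde\Theta_l-\prod\Theta_l$ as a sum over the nonempty sets $I$ of indices at which the factor $\tilde\Theta_l-\Theta_l$ is chosen. Let $[i',j')$ be the run of unperturbed indices, possibly empty, between the elements of $I$ in the left half and those in the right half. Then
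\[
(i'-i)+(j-j')\leq\sum_{l\in I}(d_l+1).
\]
Bound this run by $e^{F(i',j')}$, and every other run by the product of its numbers $e^{F(l,l+1)}$. These numbers are bounded below. So the term for $I$ has norm at most
\[
\exp\Bigl(\sum_{l=i}^{j-1}F(l,l+1)-\Def(i',j')\Bigr)\prod_{l\in I}C\theta e^{-2\eps_1kd_l}
\leq e^{F(i,j)}\prod_{l\in I}C\theta e^{-\eps_1kd_l},
\]
by \eqref{eqn:Pliss}. The sum over $I$ is at most $e^{F(i,j)}(e^{C\theta}-1)$. Finally, the frames and normal projections at the two ends change by $O(\theta)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:switch}}

Fix a small $\theta$. Let $\xi_*\in D^-$ and $\zeta_*\in D^+$ be the endpoints of a line coded by $\AAA_0^\ZZ$, and let $e$ be a unit vector in the coordinates of $\Sigma$. We claim that there are $\alpha_0,\alpha_1\in S$ and $c>0$ with this property:

\begin{enumerate}
\item[($*$)] Let $x_0\in\alpha_0^{-1}N^-$ and $x_1\in\alpha_1^{-1}N^-$, and let $y,y'\in N^+$ be within $\rho$-distance $c$ of $\zeta_*$. Then $z(x_0,y)$ and $z(x_1,y')$ lie within $\theta$ of $z(\xi_*,\zeta_*)$. The vector $z(x_1,y')-z(x_0,y)$ has length at least $c$ and makes an angle less than $\theta$ with $e$.
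\end{enumerate}

The map $\xi\mapsto z(\xi,\zeta_*)$ is continuous and injective on $D^-$, hence open. If $\Lambda=\partial X$, we can therefore find $\xi_0,\xi_1\in\Lambda\cap D^-$ near $\xi_*$ whose images differ by a positive multiple of $e$. If $d=2$, we can do so because $\Lambda$ is perfect. By (F2), there are axial elements with repelling points close to $\xi_0$ and $\xi_1$, and with attracting points in $D^+$. Their axes are marked at $1$, so they belong to $S$. High powers of them satisfy ($*$).

The triples $(\xi_*,\zeta_*,e)$ form a compact set, so finitely many pairs and one constant $c$ suffice. In the same way, finitely many pairs $\beta_0,\beta_1$ give the time-reversed statement, with the sets $\beta_jN^+$. Adding letters on the left of $\alpha_i$, or on the right of $\beta_j$, only shrinks the sets involved. So we may assume that all these words have the same length. They form $\Omega$.

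Now take $x$ and $v$ as above, and unit vectors $e,e'$ with $\HHH(z_*,z_*')(e,e')=\mu$. Choose $\alpha_0,\alpha_1$ for $e$ at the mark $1$, and $\beta_0,\beta_1$ for $e'$ at the mark $v$. Given $u$ and $\xi$, put $x_i=(u\alpha_i)^{-1}o$ and $y_j=v\beta_j\xi$, for $i,j\in\{0,1\}$. The cocycle identity gives
\[
\Delta=d(x_0,y_0)+d(x_1,y_1)-d(x_0,y_1)-d(x_1,y_0).
\]
Let the geodesic from $x_i$ to $y_j$ cross $\Sigma$ at $z_{ij}$ and $v\Sigma$ at $vz'_{ij}$. Write
\[
E[z,\tilde z;z',\tilde z']=E(z,z')+E(\tilde z,\tilde z')-E(z,\tilde z')-E(\tilde z,z').
\]
Bound $d(x_0,y_1)$ by the length of the path through $z_{00}$ and $vz'_{11}$. Bound $d(x_1,y_0)$ by the length of the path through $z_{11}$ and $vz'_{00}$. This gives the first inequality below, and the symmetric argument gives the second:
\[
E[z_{00},z_{11};z'_{00},z'_{11}]\leq\Delta\leq E[z_{01},z_{10};z'_{10},z'_{01}].
\]
The sets $vN^+$ and $v^{-1}N^-$ have $\rho$-diameter $O(16^{-n})$, so ($*$) and its reverse apply when $b$ is large. Each side is then the integral of $\HHH$ over a product of two segments, of length at least $c$, in directions $\theta$-close to $e$ and $e'$. By Lemma \ref{lem:distortion}, both sides are positive and comparable to $\mu$. Now \eqref{eqn:scale} gives the bounds on $\Delta$.

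There are $O(L^2)$ possibilities for the minimizing pair of indices and the four words. One of them occurs for a set of $x$ of measure at least $c/L^2$. Let $V$ be the set of the corresponding words $v$. Then $\nu(V)\geq c/L^2$, and \eqref{eqn:nu} gives $\sum_{v\in V}e^{-\delta|v|}\geq cb^{-\kappa/2}L^{-2}\geq b^{-\kappa}$. \qed

\section{Counting closed geodesics}\label{sec:count}

\subsection{Contraction of twisted operators}

Put $\bb=\max(|b|,2)$ and $\|f\|_b=\max\bigl(\|f\|_\infty,\Lip(f)/(C_0\bb)\bigr)$, where $C_0$ is a large constant.

\begin{proposition}\label{prop:contraction}
For all $\kappa,b_0>0$ there are $c,C>0$ such that, for $|b|\geq b_0$ and $|\sigma-\delta|\leq c\bb^{-\kappa}$,
\[
\|\LLL_{\sigma+ib}^n\|_b\leq C\exp(-cn\bb^{-\kappa}).
\]
\end{proposition}

\begin{proof}
We may assume $b>0$. Conjugating by $\varphi_\delta$ replaces $\LLL^n_{\delta+ib}$ by
\[
\mathcal M^nf(\xi)=\sum_{w\in\AAA^n}p_w(\xi)e^{-ib\tau_w(\xi)}f(w\xi).
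\]
We have $\|\mathcal M^nf\|_\infty\leq\|f\|_\infty$ and $\Lip(\mathcal M^nf)\leq C\bb\|f\|_\infty+16^{-n}\Lip(f)$. So for large $C_0$, the bound $\|f\|_b\leq1$ implies $\Lip(\mathcal M^nf)\leq\frac12C_0\bb$.

Apply Proposition \ref{prop:switch} at the frequency $\max(b,b_1)$, where $b_1$ is large and fixed. Then $c\bb^{-\kappa}\leq b\Delta\leq1$. Let $n_1=\lceil C_1\log\bb\rceil$ with $C_1$ large. Among the words of length $n_1$, consider the disjoint quadruples $\{u\alpha_iv\beta_j\}_{i,j}$, with $v\in V$ and $u$ arbitrary of the remaining length.

Let $\|f\|_b\leq1$. Within a quadruple, the four values of $f$ differ by at most $\bb^{-C_1}$, because $u$ has at least $n_1/2$ letters. The four phases have alternating sum $b\Delta$. So two of them differ by at least $b\Delta/2$ modulo $2\pi$. The quadruple therefore contributes at most
\[
\sum_{i,j}p_{u\alpha_iv\beta_j}(\xi)-c\,\bb^{-2\kappa}e^{-\delta(|u|+|v|)}
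\]
to $|\mathcal M^{n_1}f(\xi)|$. Summing over $u$ and $v$ gives $\|\mathcal M^{n_1}\|_b\leq1-c\bb^{-3\kappa}$.

Since $\delta(\AAA)<\delta$, the lengths of letters have an exponential moment. Replacing $\delta$ by $\sigma$ therefore changes the $n$th power by $O(n|\sigma-\delta|)$ in norm, provided $n|\sigma-\delta|$ is small. So the contraction persists for $|\sigma-\delta|\leq c\bb^{-4\kappa}$, and the powers below $n_1$ stay bounded. Iterate, and rename $4\kappa$ as $\kappa$.
\end{proof}

\subsection{The zeta function}

Put $Z_n(s)=\sum_{w\in\AAA^n}e^{-s\ell(w)}$. By Proposition \ref{prop:free}, the zeta function of the marked closed geodesics is $\zeta(s)=\exp\sum_nZ_n(s)/n$ for $\sigma>\delta$.

Fix $\xi_0\in Y$ and let $k=\lfloor n/2\rfloor$. If $w$ begins with $u\in\AAA^k$, then $|\ell(w)-\tau_w(u\xi_0)|\leq C16^{-k}$. Hence
\begin{equation}\label{eqn:trace}
Z_n(s)=\sum_{u\in\AAA^k}\bigl(\LLL_s^{n-k}e^{-s\tau_u}\bigr)(u\xi_0)+O\bigl(\bb\,16^{-k}\lambda(\sigma)^n\bigr).
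\end{equation}
Also $\sum_u\|e^{-s\tau_u}\|_b\leq C\lambda(\sigma)^k$.

For $s$ near $\delta$, perturbation theory gives $\LLL_s^jf=\lambda(s)^j\nu_s(f)\varphi_s+O(\theta^j\|f\|_b)$, with $\theta<1$ and $\nu_s(\varphi_s)=1$. In the Lipschitz norm,
\[
\sum_u\varphi_s(u\xi_0)e^{-s\tau_u}=\LLL_s^k\varphi_s+O\bigl(16^{-k}\lambda(\sigma)^k\bigr).
\]
So \eqref{eqn:trace} gives $Z_n(s)=\lambda(s)^n+O(\theta_1^n)$ with $\theta_1<1$. Thus $-\zeta'/\zeta-1/(s-\delta)$ is analytic near $\delta$.

For $|b|\geq b_0$ and $|\sigma-\delta|\leq c\bb^{-\kappa}$, with $c$ small, Proposition \ref{prop:contraction} and \eqref{eqn:trace} give $|Z_n(s)|\leq C\bb\exp(-cn\bb^{-\kappa})$. Take $\kappa<\frac12$, sum over $n$, and apply Cauchy's estimate. We conclude that $-\zeta'/\zeta-1/(s-\delta)$ is analytic and $O(\bb^2)$ in a region $|\sigma-\delta|\leq c\bb^{-\kappa}$.

\subsection{Proof of Theorem \ref{thm:main}}

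Let $\psi(T)=\sum_{j\ell\leq T}\ell$, summed over $j\geq1$ and the lengths $\ell$ of marked primitive closed geodesics. Put $A=T^{1/(2\kappa)}$ and $\eta=A^{-1/2}$. Let $\omega$ be a smooth probability density on $[-1,1]$, and let $\hat\omega(s)=\int\omega(t)e^{-st}\,dt$. Then
\[
\psi_\eta(T):=\int\psi(T-\eta t)\omega(t)\,dt=\frac1{2\pi i}\int_{\sigma=\delta+1/T}-\frac{\zeta'}{\zeta}(s)\,\hat\omega(\eta s)\,e^{sT}\,\frac{ds}s .
\]
On this line $|\zeta'/\zeta|\leq CT$. Move the part with $|b|\leq A$ to $\sigma=\delta-cA^{-\kappa}$. The pole contributes $\delta^{-1}e^{\delta T}(1+O(\eta))$. The new vertical segment contributes $O(A^3e^{\delta T-c\sqrt T})$. On the rest of the contour $|\eta s|\geq\sqrt A$, so the rapid decay of $\hat\omega$ makes its contribution $O(\eta e^{\delta T})$.

Since $\psi(T-\eta)\leq\psi_\eta(T)\leq\psi(T+\eta)$, we obtain
\[
\psi(T)=\delta^{-1}e^{\delta T}\bigl(1+O(T^{-1/(4\kappa)})\bigr).
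\]
The terms with $j\geq2$ contribute $O(Te^{\delta T/2})$. As $\kappa$ is arbitrary, partial summation gives the formula for $\pi_*$. Proposition \ref{prop:gap} gives it for $\pi_W$. \qed

\section{Optimality of the error term}\label{sec:sharp}

We prove Theorem \ref{thm:sharp} by attaching a sequence of handles, each pinched almost to a point. Write $P(s)=\sum_\gamma e^{-s|\gamma|}$ for the Poincar\'e series, and $N^R$ for the $R$-neighborhood of a set $N$.

Start from a pair of pants $M_0$ with funnels and $K\equiv-2$. Let $\varphi\geq0$ be a $C^2$-small compactly supported function that is a positive constant near the convex core. Then $\tilde g=e^{2\varphi}g$ has curvature less than $-1$ and a smaller critical exponent. So its Poincar\'e series satisfies $\tilde P(s_0)<\infty$ for some $s_0<\delta(M_0)$. Fix $W\supset\supp\varphi$. The metric $\tilde g$ serves only to verify SPR.

Call a complete smooth surface \emph{admissible} if $\sup K<-1$ and it has a compact convex subsurface $N$, carrying the fundamental group, outside which $K\equiv-2$. We also require that $N$ contain an isometric copy of $W$, and that $\tilde P(s_0)<\infty$.

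\subsection{Attaching one handle}

\begin{lemma}\label{lem:handle}
Let $M$ be admissible. Fix $R_1,\eps>0$ and finitely many numbers $s_i>\delta(M)$. There is a constant $C$ such that, for arbitrarily large $t$, there is an admissible surface $M'$ with these properties.
\begin{enumerate}
\item $M'$ contains $N^{R_1}$ isometrically, as a convex subset.
\item $P'(s_i)<P(s_i)+\eps$ for each $i$, and $\tilde P'(s_0)<\tilde P(s_0)+\eps$.
\item At least $t^{-C}e^{\delta(M')t}$ primitive closed geodesics of $M'$ meet $W$ and have length within $e^{-t}$ of $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The cone surface.} Fix two outward normal rays to $\partial N$ with distinct feet. Let $p,q$ be their points at a large distance $R$ from $N$. Slit $M$ along the rays beyond $p$ and $q$, and reglue crosswise. This gives a locally CAT$(-1)$ surface $M_*$ with one cone point $p\sim q$, of angle $4\pi$. It retracts along normal rays onto the convex subset $N^R/(p\sim q)$.

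An \emph{arc} is a nontrivial geodesic segment of $M$ with both endpoints in $\{p,q\}$. By strict convexity, arcs leave $p$ and $q$ strictly inward. At the cone point, two inward directions make an angle greater than $\pi$ if one is at $p$ and the other at $q$. Otherwise the angle is less than $\pi$. So the closed geodesics of $M_*$ are those of $M$, together with the cyclic concatenations of arcs that switch between $p$ and $q$ at each junction.

Each arc stays within a bounded distance, independent of $R$, of the path that descends a normal ray, crosses $N$, and climbs a normal ray. Hence, for $s>\delta(M)$,
\[
\sum_{\text{arcs}}e^{-s\cdot\text{length}}\leq Ce^{-2Rs}P(s).
\]
Segments from $o$ to $p$ or $q$ satisfy the same bound with $R$ in place of $2R$. Summing over concatenations shows that $P_*(s_i)\to P(s_i)$ as $R\to\infty$. Likewise $\tilde P_*(s_0)\to\tilde P(s_0)$. Fix $R>R_1+4$ so large that (2) holds for $M_*$.

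Let $\delta_*$ be the exponent of $M_*$. The series of arcs from $p$ to $q$ diverges at $\delta(M)$ \cite{Coo}, and these arcs concatenate freely. So $\delta_*>\delta(M)>s_0$.

\emph{Most closed geodesics use short arcs.} The orbit counting function of $M_*$ is $O(e^{\delta_*T})$ \cite{Coo}. There are at least $ce^{\delta_*T}/T$ primitive closed geodesics of length at most $T$ \cite{CK}. We discard three kinds.
\begin{itemize}
\item Those that miss the cone point number $O(e^{\delta(M)T})$.
\item Those that miss $\supp\varphi$ have the same length for $\tilde g$, so they number $O(e^{s_0T})$.
\item Those that contain a given arc of length $l$ number $O(e^{\delta_*(T-l)})$. So those that contain an arc longer than $m$ number $O(e^{\delta_*T-cm})$.
\end{itemize}
With $m=C_1\log T$ and $C_1$ large, at least $ce^{\delta_*T}/T$ closed geodesics remain.

\emph{Adjusting the arcs.} For large $R$, an arc comes within distance $3$ of $p$ or $q$ only along its first and last stretches. There is $B$ such that distinct oriented arcs of length at most $m$, starting at the same point, make an angle at least $e^{-Bm}$. Indeed, the curvature of $M$ is bounded. If the angle were smaller, lifts of the two arcs would stay within distance $1$ until the shorter one ends. The longer one would then be on its last stretch toward the same endpoint, and the arcs would be equal.

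So the parts of these arcs at distance between $1$ and $2$ from their endpoints have disjoint $ce^{-Bm}$-tubes. Put $\eta=e^{-3Bm}=T^{-3BC_1}$. By Lemma \ref{lem:tune}, a $C^2$-small conformal change rounds the length of each of these arcs up to a multiple of $\eta$. All the remaining closed geodesics now have length in $\eta\ZZ\cap[0,2T]$. So at least $c\eta e^{\delta_*T}/T^2$ of them have a common length $t$. The upper bound on orbit counting forces $t\geq T/2$, and the rounding adds less than $1$, so $t\leq T+1$.

\emph{Smoothing.} We smooth the cone point, in the spirit of \cite{GT}. In a conformal coordinate $z$ there, the metric is $e^{2f}|dz|^2$, where $f-\log|z|$ is smooth. Let $e^{2f_0}|dz|^2$ be a smooth metric of curvature $-2$. Replace $f$ by a regularized maximum of $f$ and $f_0-A$. This keeps $\sup K<-1$. As $A\to\infty$, the change is confined to a shrinking disc, and each closed geodesic converges, together with its length. For large $A$ we obtain (3). Both changes only increase the metric, so (2) persists and $\delta(M')\leq\delta_*$. Neither change touches $N^{R_1}$.
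\end{proof}

\subsection{Proof of Theorem \ref{thm:sharp}}

Apply Lemma \ref{lem:handle} repeatedly, with $\eps=2^{-k}$ and $R_1=k$, to obtain surfaces $M_k$, constants $C_k$ and lengths $t_k\to\infty$. Choose $t_k$ so large that $\omega\leq t_k^{-C_k-2}$ on $[t_k-1,t_k+1]$. At all later stages, include $s_k=\delta(M_k)+1/t_k$ among the numbers $s_i$.

The convex subsurfaces increase to a complete smooth surface with $K\leq-1$. It contains all the closed geodesics constructed, with the same lengths. Its Poincar\'e series converges at each $s_k$, so $\delta(M_0)\leq\delta\leq\delta(M_k)+1/t_k$. Also $\tilde P(s_0)<\infty$.

If $B(o,R)$ projects onto a set containing $\supp\varphi$, then the elements of $\Gamma_R$ have the same displacement for $g$ and $\tilde g$, up to a constant. So $\delta(\Gamma_R)\leq s_0<\delta$, and the surface is SPR.

Across the interval $[t_k-e^{-t_k},t_k+e^{-t_k}]$, the function $\pi_W$ increases by at least $t_k^{-C_k}e^{\delta t_k-1}$. The function $\li(e^{\delta T})$ increases by $O(e^{(\delta-1)t_k})$. If the $t_k$ were chosen large enough, the error at one of the two endpoints is at least $t_k^{-C_k-1}e^{\delta t_k}$. This proves the theorem. \qed

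\section{Generic metrics}\label{sec:generic}

We now prove Theorem \ref{thm:generic}. For $g$-orthonormal vectors $e_1,e_2$,
\begin{equation}\label{eqn:curv}
e^{2u}K_u=K-\Hess u(e_1,e_1)-\Hess u(e_2,e_2)+(e_1u)^2+(e_2u)^2-|\nabla u|^2 .
\end{equation}
This gives the stated curvature bounds.

The metrics $g$ and $g_u$ are $e^{\eps_0}$-bi-Lipschitz. By the Morse lemma, their geodesics stay a uniformly bounded distance apart. So for large $R'$, the set $\Gamma_{R'}$ of $g_u$ lies in $F\Gamma_RF$, where $\Gamma_R$ refers to $g$ and $F$ is finite. Hence $g_u$ is SPR when $\eps_0$ is small. Convergence in $\UUU$ implies uniform convergence, so $\delta$ depends continuously on $u$.

\subsection{Clusters}

The constant $R_0$ below is fixed in Step 2 of \S\ref{sec:dense}. Distances between tangent vectors are measured with a fixed invariant metric on $TX$.

\begin{definition}\label{def:cluster}
Let $\UUU_\eps$ be the set of $u\in\UUU$ for which $g_u$ has the following data: a number $T>1/\eps$; a unit vector $v$ at a point $o'\in B(o,R_0)$; points $x,y\in\Gamma o\cap B(o,\eps T)$; and a finite set $\CCC\subset\Gamma$ with $\#\CCC>e^{(\delta-\eps)T}$. Every $\gamma\in\CCC$ must satisfy two conditions.
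\begin{enumerate}
\item It has an axis that meets $B(o',1)$, and $|\ell(\gamma)-T|<e^{-T}$.
\item Every geodesic from $\overline B(x,1/\eps)$ to $\overline B(\gamma y,1/\eps)$, suitably parametrized, has velocity at distance less than $e^{-T}$ from $v$ at time $0$, and from $\gamma v$ at time $T$.
\end{enumerate}
\end{definition}

These are strict inequalities on compact families of geodesics, so $\UUU_\eps$ is open. We show in \S\ref{sec:dense} that it is dense. The following lemma then completes the proof.

\begin{lemma}
If $u\in\UUU_\eps$ for arbitrarily small $\eps$, then $g_u$ has properties \textup{(1)} and \textup{(2)} of Theorem \ref{thm:generic}.
\end{lemma}

\begin{proof}
Constants in this proof depend on $u$, but not on $\eps$. A conjugacy class contains $O(T)$ elements of $\CCC$, and $O(e^{2\delta T/3})$ of the classes are not primitive. Suppose that $W$ contains the projection of $B(o,R_0+1)$. Then $\pi_W$ increases by at least $ce^{(\delta-\eps)T}/T$ across an interval of length $2e^{-T}$. This rules out a power saving. By Proposition \ref{prop:gap}, the choice of $W$ does not matter.

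For (2), put $\alpha=e^{-\sqrt\eps T}$. Take a smooth $0\leq f\leq1$ that equals $1$ on the $3\alpha$-ball about $v$, is supported in the $4\alpha$-ball, and has $\|f\|_{C^k}\leq C_k\alpha^{-k}$. Recall that $m$ is proportional to
\[
e^{2\delta(\xi|\zeta)_o}\,d\mu_o(\xi)\,d\mu_o(\zeta)\,dt,
\]
where $\mu_o$ is the Patterson--Sullivan measure and $(\xi|\zeta)_o$ is the Gromov product. A line spends time $O(\alpha)$ in the lifted ball, so $\int f\,dm\leq C\alpha$.

Let $\gamma\in\CCC$. By Sullivan's shadow lemma \cite{Coo,Rob}, the lines passing through $B(x,1/\eps)$ and then $B(\gamma y,1/\eps)$ have measure at least
\[
ce^{-\delta d(x,\gamma y)}\geq ce^{-\delta(1+2\eps)T}.
\]
By Definition \ref{def:cluster}, each of them contains an interval of length $c\alpha$, near $v$, on which $f=f\circ\phi_T=1$. Different $\gamma$ give disjoint sets of vectors. Hence
\[
\int f\cdot(f\circ\phi_T)\,dm\geq c\alpha e^{-(1+2\delta)\eps T}.
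\]
For small $\eps$, this exceeds $(\int f\,dm)^2+\alpha^2$. Exponential mixing would give $\alpha^2\leq C\alpha^{-2k}e^{-cT}$, which is false for small $\eps$.
\end{proof}

\subsection{Density of clusters}\label{sec:dense}

Fix $u\in\UUU$, a small $\eps>0$, and a compact set $M_1\subset M$. Replacing $u$ by $(1-t)u$, with $t$ small, we may assume that the inequalities defining $\UUU$ have room to spare. We can then add to $u$ any compactly supported $u'$ that is sufficiently $C^1$-small and has $-t\eps_0g\leq\Hess u'\leq tHg$. We find such a $u'$, vanishing on $M_1$, with $u+u'\in\UUU_\eps$. This proves density.

We work with the metric $g_u$. Fix $\beta>0$ much smaller than $\eps/(1+\delta)$. The perturbations will be so small in $C^0$ that their effect on $\delta$ is negligible compared with $\beta$.

\emph{Step 1: a large compact subsystem.} Apply \S\ref{sec:coding}. By \eqref{eqn:nu}, there is a finite alphabet $\AAA_0$ whose words have exponent greater than $\delta-\beta$. The lines coded by $\AAA_0^\ZZ$ lie over a compact set $Q$. Choose $B\geq1$ so that, over the neighborhood $Q^3$, Jacobi fields grow at most like $e^{Bt}$. Put
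\[
n=\lceil5B/\beta\rceil,\qquad\chi=5n/\beta .
\]

\emph{Step 2: a closed geodesic with a long excursion.} There are a finite set $F\subset\Gamma$ and a constant $R_0$ with the following standard property. For every $\gamma$, some element of $\gamma F$ has an axis that meets $B(o,R_0-1)$ and $B(\gamma o,R_0-1)$. By the Morse lemma, $R_0$ can be taken independent of $u$.

Since $M$ is not convex cocompact, every set $\Gamma_R$ is infinite. Apply the property to a long element of $\Gamma_R$, with $R$ large. We obtain a closed geodesic $A$ that meets the projection of $B(o,R_0)$, and an arc $I\subset A$ of more than half its length. The arc $I$ is long, it avoids $M_1\cup Q^4$, and $tH$ is as large as we like near it.

\emph{Step 3: making $A$ very unstable.} Put $H_1=17\chi^2$. Let $0\leq\psi\leq1$ be a smooth cutoff on $I$ that vanishes near the ends of $I$ and near the self-crossings of $A$. We take $\psi=1$ off a set of very small length.

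Given small $\varrho$ and $\eps'$, choose a decreasing cutoff $\psi_0$ supported in $[0,\varrho]$, equal to $1$ near $0$, with $r\psi_0'(r)\geq-\eps'/H_1$. This is possible because $\int_0dr/r$ diverges. Define $h$ by $h'(r)=H_1r\psi_0(r)$ and $h(\varrho)=0$. Then
\[
-\eps'\leq h''\leq H_1,\qquad0\leq h'/r\leq H_1 .
\]
In Fermi coordinates $(s,y)$ along $I$, add $\psi(s)h(|y|)$ to $u$. As $\varrho\to0$, this function tends to $0$ in $C^1$, and its Hessian lies between $-2\eps'$ and $2H_1$. So the perturbation is allowed.

Its gradient is tangent to $A$, so $A$ remains a geodesic. By \eqref{eqn:curv}, planes containing $\dot A$ now have curvature at most $-\psi H_1/2$ along $I$. Jacobi field comparison shows that the normal Lyapunov exponents of $A$ have modulus at least $\sqrt{H_1}/4>\chi$.

Let $a\in\Gamma$ translate along a lift of $A$, and let $v$ be its velocity at a point $o'\in B(o,R_0)$. The local stable manifold theorem gives $r_2,C>0$ with this property:

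\begin{enumerate}
\item[($**$)] A geodesic that follows the axis within distance $r_2$ during $[-t,t]$ has, at time $0$, velocity within $Ce^{-\chi t}$ of a velocity of the axis. The same is true if it starts on the axis and follows it during $[0,t]$.
\end{enumerate}
The second statement holds because the fibers of $T^1M$ are transverse to the weak stable manifold of $A$.

\emph{Step 4: a family of loops.} Fix a letter $e\in\AAA_0$. For a word $w$ in $\AAA_0$, put
\[
\gamma_w=a^Le^jwe^ja^L,\qquad\sigma_w=[o',\gamma_wo'] .
\]
Let $c^+$ be the line from $a^-$ to $e^+$, and $c^-$ the line from $e^-$ to $a^+$.

Given $r_3>0$, fix $j$ large. By (F1) and convexity of the distance, for all large $L$ and all $w$ the projection of $\sigma_w$ consists of five arcs. The first and last stay within $r_3$ of $A$ and have length $L\ell(a)-O(1)$. The second and fourth are $r_3$-close in $C^1$ to fixed compact arcs of $c^+$ and $c^-$. The third stays within $r_3$ of $Q$.

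In $M$, the geodesics $A$, $c^+$ and $c^-$ are distinct, even up to orientation, as their asymptotic behavior shows. So their crossings and self-crossings are countable. Since $c^+$ accumulates on $A$, we can choose a point of $c^+$ near $I$ that is none of these. It is the center of a small ball $D$, disjoint from $A\cup M_1\cup Q^3$, that meets $c^+\cup c^-$ in a single arc. For $r_3$ small, each $\sigma_w$ passes through $D$ only along its second arc.

For arbitrarily large $m$, there are at least $e^{(\delta-2\beta)m}$ words with $|w|\in[m,m+1]$. Put $L=\lceil\beta m/\ell(a)\rceil$. Pass to a subfamily $\mathcal W$, with $\#\mathcal W\geq e^{(\delta-3\beta)m}$, such that:
\begin{itemize}
\item the points $wo$ are pairwise at least $R_2$ apart, for a large constant $R_2$;
\item the lengths of the $\sigma_w$ lie in an interval of length $1/m$.
\end{itemize}

We claim that distinct $\sigma_w,\sigma_{w'}$ are at least $e^{-2Bm}$ apart in $D$. Suppose not. They start at the same point, so by convexity their velocities in $D$ are $O(e^{-2Bm})$-close. From there, $\sigma_w$ needs time $m+O(1)$ to pass near $a^Le^jwo$, and it spends all but a bounded part of this time over $Q^1$. So the two geodesics are still within distance $1$ at that moment. This gives $d(wo,w'o)=O(1)$, which is impossible if $R_2$ is large.

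Put $\eta=e^{-5Bm}$. By Lemma \ref{lem:tune}, a conformal change supported in $D$, of $C^2$-size $O(e^{-Bm})$, rounds the length of each $\sigma_w$ up to a multiple of $\eta$. The $\sigma_w$ remain geodesics, and ($**$) remains true after decreasing $r_2$.

\emph{Step 5: concatenation.} By ($**$), each $\sigma_w$ starts and ends within angle $O(e^{-\chi\beta m})=O(e^{-5nm})$ of $v$, modulo $\Gamma$. The sums of the lengths of $n$ such loops take at most $2/\eta$ values. So some value $T\leq(1+3\beta)nm$ is taken by at least
\[
\tfrac12\eta\,(\#\mathcal W)^n\geq\tfrac12e^{(\delta-4\beta)nm}>e^{(\delta-\eps/2)T}
\]
sequences $(w_1,\dots,w_n)$. Let $\CCC$ be the set of their products $\gamma_{w_1}\cdots\gamma_{w_n}$.

In a Hadamard manifold, a broken geodesic of length $T$ with total turning angle $\Theta<1$ stays within $O(T\Theta)$ of its chord. The chord has length at least $T\cos\Theta$, and its end directions are within $\Theta$ of those of the path. Here $\Theta=o(e^{-2T})$.

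So for $\gamma\in\CCC$, the segment $[o',\gamma o']$ passes extremely close to each partial product $\gamma_{w_1}\cdots\gamma_{w_i}o'$. It does so at a time determined by $i$ up to $O(1/m)$. Hence distinct sequences have distinct products.

The segment projects to a loop that closes with angle $o(e^{-2T})$. Since the curvature is at most $-\frac12$, condition (1) of Definition \ref{def:cluster} follows.

Finally, put $x=a^{-L}o$ and $y=a^Lo$. A geodesic from $\overline B(x,1/\eps)$ to $\overline B(\gamma y,1/\eps)$ follows the axis of $a$ for time $\beta m-O(1)$ on both sides of $o'$. It follows the translated axis for the same time on both sides of $\gamma o'$. So ($**$) gives condition (2) when $m$ is large. Thus the perturbed function lies in $\UUU_\eps$, and Theorem \ref{thm:generic} is proved. \qed

\begin{thebibliography}{CDST}

\bibitem[Bal]{Bal} W. Ballmann, \emph{Lectures on spaces of nonpositive curvature}, Birkh\"auser, 1995.

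\bibitem[BF]{BF} M. Bestvina and K. Fujiwara, \emph{A characterization of higher rank symmetric spaces via bounded cohomology}, Geom. Funct. Anal. 19 (2009).

\bibitem[Bow]{Bow} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.

\bibitem[Can]{Can} S. Cantrell, \emph{Mixing of the Mineyev flow, orbital counting and Poincar\'e series for strongly hyperbolic metrics}, arXiv:2210.11558.

\bibitem[CTW]{CTW} V. Climenhaga, D. J. Thompson and T. Wang, \emph{Thermodynamic formalism for non-compact systems with expansivity and specification}, arXiv:2606.20405.

\bibitem[CP]{CP} P. Colognese and M. Pollicott, \emph{Volume growth for infinite graphs and translation surfaces}, Contemp. Math. 744 (2020).

\bibitem[Coo]{Coo} M. Coornaert, \emph{Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov}, Pacific J. Math. 159 (1993).

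\bibitem[CK]{CK} M. Coornaert and G. Knieper, \emph{Growth of conjugacy classes in Gromov hyperbolic groups}, Geom. Funct. Anal. 12 (2002).

\bibitem[CDST]{CDST} R. Coulon, R. Dougall, B. Schapira and S. Tapie, \emph{Twisted Patterson--Sullivan measures and applications to amenability and coverings}, arXiv:1809.10881.

\bibitem[CS]{CS} V. Cyr and O. Sarig, \emph{Spectral gap and transience for Ruelle operators on countable Markov shifts}, Comm. Math. Phys. 292 (2009).

\bibitem[Dol1]{Dol1} D. Dolgopyat, \emph{On decay of correlations in Anosov flows}, Ann. of Math. 147 (1998).

\bibitem[Dol2]{Dol2} D. Dolgopyat, \emph{Prevalence of rapid mixing in hyperbolic flows}, Ergodic Theory Dynam. Systems 18 (1998).

\bibitem[DJ]{DJ} D. Dolgopyat and D. Jakobson, \emph{On small gaps in the length spectrum}, arXiv:1602.04532.

\bibitem[GLP]{GLP} P. Giulietti, C. Liverani and M. Pollicott, \emph{Anosov flows and dynamical zeta functions}, Ann. of Math. 178 (2013).

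\bibitem[GT]{GT} M. Gromov and W. Thurston, \emph{Pinching constants for hyperbolic manifolds}, Invent. Math. 89 (1987).

\bibitem[Ham]{Ham} U. Hamenst\"adt, \emph{Rank-one isometries of proper CAT$(0)$-spaces}, arXiv:0810.3794.

\bibitem[KM]{KM} A. Karlsson and G. Margulis, \emph{A multiplicative ergodic theorem and nonpositively curved spaces}, Comm. Math. Phys. 208 (1999).

\bibitem[LP]{LP} J. Li and W. Pan, \emph{Exponential mixing of geodesic flows for geometrically finite hyperbolic manifolds with cusps}, Invent. Math. 231 (2023).

\bibitem[Lin]{Link} G. Link, \emph{Equidistribution and counting of orbit points for discrete rank one isometry groups of Hadamard spaces}, arXiv:1808.03223.

\bibitem[LL]{LL} F. Liu and X. Liu, \emph{Measure of maximal entropy for geodesic flows on noncompact manifolds of nonpositive curvature}, arXiv:2610.37439.

\bibitem[Mar]{Mar} G. Margulis, \emph{On some aspects of the theory of Anosov systems}, Springer, 2004.

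\bibitem[MU]{MU} R. D. Mauldin and M. Urba\'nski, \emph{Graph directed Markov systems}, Cambridge University Press, 2003.

\bibitem[Nau]{Nau} F. Naud, \emph{Expanding maps on Cantor sets and analytic continuation of zeta functions}, Ann. Sci. \'Ec. Norm. Sup\'er. 38 (2005).

\bibitem[Pol]{Pol} M. Pollicott, \emph{On the rate of mixing of Axiom A flows}, Invent. Math. 81 (1985).

\bibitem[PS1]{PS1} M. Pollicott and R. Sharp, \emph{Exponential error terms for growth functions on negatively curved surfaces}, Amer. J. Math. 120 (1998).

\bibitem[PS2]{PS2} M. Pollicott and R. Sharp, \emph{Error terms for closed orbits of hyperbolic flows}, Ergodic Theory Dynam. Systems 21 (2001).

\bibitem[Riv]{Riv} J. Rivera-Letelier, \emph{A connecting lemma for rational maps satisfying a no-growth condition}, Ergodic Theory Dynam. Systems 27 (2007).

\bibitem[Rob]{Rob} T. Roblin, \emph{Ergodicit\'e et \'equidistribution en courbure n\'egative}, M\'em. Soc. Math. Fr. 95 (2003).

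\bibitem[ST1]{ST1} B. Schapira and S. Tapie, \emph{Regularity of entropy, geodesic currents and entropy at infinity}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021).

\bibitem[ST2]{ST2} B. Schapira and S. Tapie, \emph{Narrow equidistribution and counting of closed geodesics on noncompact manifolds}, arXiv:1907.10898.

\bibitem[Sch]{Sch} E. Schenck, \emph{Exponential gaps in the length spectrum}, arXiv:1806.06764.

\bibitem[Yan]{Yang} W. Yang, \emph{Statistically convex-cocompact actions of groups with contracting elements}, Int. Math. Res. Not. (2019); arXiv:1612.03648.

\end{thebibliography}

\end{document}
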